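\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\mmse}{\mathrm{mmse}}
\newcommand{\tmmse}{\mathrm{tmmse}}

\begin{document}
\title{Mutual Information and Recovery Threshold of\\ Overcomplete Tensor Decomposition at the Critical Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A symmetric tensor of order $p\ge3$ in dimension $n$ is formed by adding $M$ rank-one terms with independent Gaussian components, and is observed in Gaussian noise. Exact information theoretic results for this problem have been confined to ranks far below $n^{p-1}$, the scale at which unknowns and observations balance. We solve the model at that scale. For every signal-to-noise ratio and every ratio of unknowns to observations, we prove a single letter formula for the mutual information, and deduce the minimal mean-square error. We also locate the sharp threshold for weak recovery of the components. It is finite exactly when the rank is asymptotically a fraction less than one of the generic rank.

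The proof transfers to tensors a mechanism from random linear estimation: a relation between two mean-square errors, which is established on a sub-extensive set of measurements and then integrated. No random measurement matrix is available here. We show instead that the optimal estimator of a codimension-two face of the tensor is asymptotically a regression on linear and bilinear features, and we compute its error.
\end{abstract}

\section{Introduction}
Writing a tensor as a sum of rank-one terms is a basic step in source separation, in learning latent variable models, and in the method of moments. Unlike a matrix, a tensor of order $p\ge3$ determines its components even when their number $M$ greatly exceeds the dimension $n$. Up to a few exceptions, the generic rank of a complex symmetric tensor is $\lceil\binom{n+p-1}{p}/n\rceil$ \cite{AH}, and generic tensors of smaller rank have a unique decomposition \cite{COV}. These algebraic statements give no quantitative robustness to noise. How much can be inferred from a noisy tensor whose rank is of the critical order $n^{p-1}$?

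Exact answers are known at low rank. For $M=1$, the mutual information (MI), the minimal mean-square error (MMSE) and the recovery threshold were obtained in \cite{LMLKZ,JLM}. Fixed rank is treated in \cite{CMX}, and recently in \cite{MR}. Detection of a slowly growing number of spikes is studied in \cite{CHL}. For random tensors with $M\gg n$, attention has gone mostly to algorithms: when $p=3$, polynomial time decomposition is possible up to about $n^{3/2}$ components \cite{MSS}, and low-degree polynomials fail beyond \cite{Wein}. To our knowledge, no exact formula or sharp noise threshold has been proved for $M$ of order $n^{p-1}$.

The matrix case shows that this scale is delicate. A replica formula with scalar order parameters was proposed for extensive-rank matrix factorization in \cite{KKMSZ}, but it neglects correlations that turn out to matter \cite{MKMZ,BCKO}. For sparsely sampled tensors of large rank, a non-rigorous replica analysis appears in \cite{CNYOY}.

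We prove that a formula with one scalar order parameter is exact for fully observed tensors of every order $p\ge3$ at the critical rank, when the components are Gaussian. The formula yields an explicit recovery threshold.

The strategy comes from the work of Barbier, Macris, Dia and Krzakala on random linear estimation \cite{BMDK}. They show that a signal error $E$ and the measurement error are linked, at noise variance $\Delta$, by the map $E\mapsto E/(1+E/\Delta)$, even on a sub-extensive set of measurements. They then obtain the MI by integrating the I-MMSE relation. Their proof of the link integrates by parts over a known Gaussian matrix, whereas a tensor is ``measured'' by its own unknown components. Our main task is to prove the same link without such a matrix. To pass through the phase transition, for which \cite{BMDK} uses spatial coupling, we read the link as a Hamilton--Jacobi equation, as Mourrat does at rank one \cite{Mourrat}. We also borrow the blowing-up method of \cite{AGK}. Our use of several independent Gaussian rows to linearize an estimator is in the spirit of the doubling argument of \cite{GN}.

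The Gaussian prior is essential to that linearization, and other priors are not treated. All results are information theoretic, and no efficient algorithm is claimed.

\section{Setting}
We write $|\cdot|$ for the Euclidean norm of a vector, matrix or tensor, $\|\cdot\|$ for the operator norm, and $\circ$ for the entrywise product.

\subsection{Random overcomplete tensor decomposition}
Fix $p\ge3$. Let $X\in\R^{n\times M}$ have i.i.d.\ $\mathcal N(0,1)$ entries. Its columns $x_\mu\in\R^n$ are the \emph{components}, and its rows are denoted $\xi_i\in\R^M$. For a set $J$ of rows, $\xi_J$ is the entrywise product of the $\xi_i$, $i\in J$. For every $J\subset[n]$ of size $p$ one observes
\begin{equation}\label{model}
Y_J=\sqrt\lambda\,S_J+Z_J,\qquad S_J=\frac1{\sqrt M}\sum_{\mu=1}^M\xi_{J\mu},
\end{equation}
with i.i.d.\ standard Gaussian noise. Thus $S$ lists the entries with distinct indices of $M^{-1/2}\sum_\mu x_\mu^{\otimes p}$. With $D=\binom np$, we let $n\to\infty$ so that
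\[
nM/D\to\rho\in(0,\infty).
\]
The value $\rho=1$ corresponds to the generic rank. We also allow a side channel $R=\sqrt s\,X+W$ with independent standard Gaussian noise $W$. The original problem is $s=0$. The tensor and factor MMSE are
\[
\tmmse_n=\E\big(S_J-\E[S_J|Y,R]\big)^2,\qquad \mmse_n=\E\big(X_{i\mu}-\E[X_{i\mu}|Y,R]\big)^2 .
\]
Without the side channel the order of the components is lost, so we measure their recovery by
\[
Q_n(\lambda)=\sup_{v}\frac1{nM}\sum_{\mu=1}^M\E\max_{\nu\le M}\big(x_\mu\cdot v_\nu(Y)\big)^2 .
\]
The supremum is over all, possibly randomized, estimators returning $M$ unit vectors.

\subsection{Replica symmetric formula}
For $q\in[0,1)$ define the replica symmetric (RS) potential
\begin{equation}\label{potential}
i^{\rm RS}(q;\lambda,s)=\frac12\ln\big(1+\lambda(1-q^p)\big)+\frac\rho2\big(s(1-q)-q-\ln(1-q)\big).
\end{equation}
Its minimizer is denoted $\tilde q$ when it is unique.

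\begin{definition}[Information theoretic threshold]
Set
\begin{equation}\label{threshold}
\kappa_c=\inf_{0<q<1}\frac{1-\big((1-q)e^q\big)^\rho}{q^p},\qquad \lambda_c=\frac{\kappa_c}{1-\kappa_c}\in(0,\infty].
\end{equation}
\end{definition}

\section{Main Results}
\subsection{Mutual information, MMSE and recovery of the components}
\begin{theorem}[RS formula]\label{thm:main}
For all $p\ge3$, $\rho>0$ and $\lambda,s\ge0$,
\[
\lim_{n\to\infty}\frac1D I(X;Y,R)=\min_{q\in[0,1)}i^{\rm RS}(q;\lambda,s).
\]
\end{theorem}

\begin{corollary}[Tensor and factor MMSE]\label{cor:mmse}
If $\lambda>0$ and the minimizer is unique, then
\[
\lim_{n\to\infty}\tmmse_n=\frac{1-\tilde q^{\,p}}{1+\lambda(1-\tilde q^{\,p})}.
\]
If moreover $s>0$, then $\mmse_n\to1-\tilde q$.
\end{corollary}
\begin{IEEEproof}
By the envelope theorem, the partial derivatives of the minimum are those of \eqref{potential} at $\tilde q$. The MI is concave in each parameter, so its derivatives converge. Now use \eqref{immse} below.
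\end{IEEEproof}

\begin{theorem}[Sharp threshold for weak recovery]\label{thm:rec}
Let $s=0$. If $\lambda<\lambda_c$, then $Q_n(\lambda)\to0$. If $\lambda>\lambda_c$, then
\[
0<\liminf_{n\to\infty} Q_n(\lambda)\le\limsup_{n\to\infty} Q_n(\lambda)\le\tilde q .
\]
Moreover $\lambda_c<\infty$ if and only if $\rho<1$.
\end{theorem}

We do not prove that the value $\tilde q$ is attained at $s=0$. By Corollary~\ref{cor:mmse}, it is attained in the limit of a vanishing side channel.

\begin{remark}[Repeated indices]\label{rem:full}
One may observe in addition the entries whose index $J$ is a multiset, with noise variance equal to the product of the factorials of the multiplicities. This \emph{full model} is invariant under $X\mapsto OX$ for orthogonal $O$. It has $O(n^{p-1})$ additional entries, each of bounded variance, so they carry $o(D)$ information. In particular Theorem~\ref{thm:main} holds for it too.
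\end{remark}

\subsection{The phase transition scenario}\label{sec:scenario}
Take $s=0$. The following facts about the potential are checked in Appendix~\ref{app:potential}. For $\lambda<\lambda_c$ its unique minimizer is $\tilde q=0$. The MI is then $\frac12\ln(1+\lambda)$, as for a tensor with independent Gaussian entries, and rescaling $Y$ is an optimal denoiser. For $\lambda>\lambda_c$ the unique minimizer is the largest solution in $(0,1)$ of
\begin{equation}\label{fp}
p\lambda q^{p-2}(1-q)=\rho\big(1+\lambda(1-q^p)\big).
\end{equation}
For $\rho\ge1$ the first regime covers every finite $\lambda$. As an illustration, $p=3$ and $\rho=1/2$ give $\lambda_c\approx1.82$, where $\tilde q$ jumps from $0$ to about $0.75$.

\section{Strategy of proof}
For random variables, $U_n=O(a_n)$ means that $U_n/a_n$ is bounded in every $L^r$, $r<\infty$, and $U_n=o(a_n)$ means that it tends to $0$ in every such $L^r$. Given the former, the latter follows from convergence in probability.

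\subsection{Regular points}
We keep $M$ and $D$ tied to $n$ but vary the number $N$ of rows, \emph{always with $N=n+o(n)$}. The $N$-system consists of the first $N$ rows of an infinite Gaussian array, and of the observations $\cD_N$, from both channels, that involve only these rows. Brackets $\langle-\rangle$ denote the posterior average given $\cD_N$, and $X'$ denotes an independent posterior sample, or replica. By the Bayes formula the true $X$ is distributed like one more replica. Set $m_\mu=\langle x_\mu\rangle$.

Let $F_N(\lambda,s)=I(X;\cD_N)/D$. The MI of a Gaussian vector channel is jointly concave in the signal-to-noise ratios of its coordinates \cite{PP}, so $F_N$ is concave. The I-MMSE relation \cite{GSV} reads
\begin{equation}\label{immse}
\partial_\lambda F_N=\frac{1}{2D}\binom Np\tmmse_N,\qquad\partial_sF_N=\frac{NM}{2D}\,\mmse_N .
\end{equation}
Both errors lie in $[0,1]$. By the Arzel\`a--Ascoli theorem, it therefore suffices to identify every subsequential limit $F$ of $F_n$. We fix one, and take all limits along its subsequence. One more row brings $O(M)$ observations of bounded signal-to-noise ratio, so $F_N\to F$ as well.

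Call $(\lambda,s)\in(0,\infty)^2$ \emph{regular} if $F$ is differentiable there. Almost every point is regular. At such a point define
\[
q=1-\tfrac2\rho\,\partial_sF,\qquad\tau=2\,\partial_\lambda F .
\]
Gradients of concave functions converge along any sequence approaching a differentiability point of the limit \cite[Theorem 24.5]{Rock}. Hence
\begin{equation}\label{stab}
\mmse_N(\lambda_n,s_n)\to1-q,\qquad\tmmse_N(\lambda_n,s_n)\to\tau\qquad\text{whenever }(\lambda_n,s_n)\to(\lambda,s).
\end{equation}

\begin{lemma}[Sub-extensive advice]\label{lem:advice}
Let $\cA$ be any random variable with $I(X;\cA|\cD_N)=o(D)$. For all $\lambda,s\ge0$,
\begin{equation}\label{advice}
\liminf\frac1{NM}\E\big|X-\E[X|\cD_N,\cA]\big|^2\ge\frac2\rho\,\partial_s^+F(\lambda,s).
\end{equation}
At a regular point, $\E|\E[X|\cD_N,\cA]-\langle X\rangle|^2=o(D)$. Consequently $\sum_\mu\E(x_\mu-m_\mu)\cdot\hat x_\mu=o(D)$ for any functions $\hat x_\mu$ of $(\cD_N,\cA)$ with $\sum_\mu\E|\hat x_\mu|^2=O(D)$.
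\end{lemma}
\begin{IEEEproof}
Let $R'=\sqrt\epsilon X+W'$ with fresh noise. Then
\[
D\big(F_N(\lambda,s+\epsilon)-F_N(\lambda,s)\big)=I(X;R'|\cD_N)\le o(D)+I(X;R'|\cD_N,\cA).
\]
The last term is at most $\frac\epsilon2\E|X-\E[X|\cD_N,\cA]|^2$. Let $n\to\infty$ and then $\epsilon\to0$ to get \eqref{advice}. The other claims follow from \eqref{stab}, the Pythagorean identity and Cauchy--Schwarz.
\end{IEEEproof}

\subsection{Slices, faces and the MMSE relation}
For $1\le k\le p-1$, let $B_k$ be the $\binom Nk\times M$ matrix with rows $\xi_J$, where $J\subset[N]$ has size $k$. Appendix~\ref{app:norm} shows that
\begin{equation}\label{norm}
\|B_k\|=O(\sqrt M).
\end{equation}
A row $i>N$ is called \emph{fresh}. Its \emph{slice} $y_i$ lists the entries $Y_{J\cup\{i\}}$ with $J\subset[N]$, followed by the $i$-th row of $R$. The \emph{face} $y_{ij}$ of two fresh rows lists the $d=\binom N{p-2}$ entries $Y_{J\cup\{i,j\}}$ with $J\subset[N]$. Writing $C=B_{p-2}$,
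\begin{equation}\label{slice}
y_i=H\xi_i+z_i,\quad H=\begin{pmatrix}\sqrt{\lambda/M}\,B_{p-1}\\ \sqrt s\,\Id\end{pmatrix},\qquad
y_{ij}=\sqrt\lambda\,w_{ij}+z_{ij},\quad w_{ij}=\frac{C(\xi_i\circ\xi_j)}{\sqrt M}.
\end{equation}
A slice is thus a linear estimation problem whose matrix is only partly known. A face will be our sub-extensive set of measurements. Define
\[
\mathrm{lin}_N=\min_L\frac1M\E|\xi_i-Ly_i|^2,\qquad
\mathrm{bil}_N=\min_{U,T}\frac1d\E|w_{ij}-Uy_{ij}-T(y_i\otimes y_j)|^2,
\]
where $L,U,T$ are linear maps that may depend on $\cD_N$ in any way.

\begin{lemma}[Linearization]\label{lem:lin}
Let $\lambda>0$, $s\ge0$, $K=\lfloor\sqrt n\rfloor$, $\delta=n^{-1/10}$ and $(\lambda',s')=(\lambda,s)/(1+\delta)$. Then
\begin{align*}
\mmse_{N+1}(\lambda,s)&\le\mathrm{lin}_N\le\mmse_{N-2K+1}(\lambda',s')+o(1),\\
\tmmse_{N+2}(\lambda,s)&\le\mathrm{bil}_N\le\tmmse_{N-2K+2}(\lambda',s')+o(1).
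\end{align*}
\end{lemma}

This is proved in Section~\ref{sec:lin}. At a regular point it gives $\mathrm{lin}_N\to1-q$ and $\mathrm{bil}_N\to\tau$. In Sections~\ref{sec:overlap}--\ref{sec:link} we compute $\mathrm{bil}_N$, with the following outcome.

\begin{proposition}[MMSE relation]\label{prop:rel}
At every regular point,
\[
\tau=\frac{1-q^p}{1+\lambda(1-q^p)} .
\]
\end{proposition}

\subsection{The integration argument}
We deduce Theorem~\ref{thm:main}. For $v\in[0,1]$ let
\[
\mathcal H(\lambda,v)=\frac12\,\frac{1-(1-v)^p}{1+\lambda(1-(1-v)^p)} .
\]
This function is concave in $v$, and $0\le\partial_v\mathcal H\le p/2$. Proposition~\ref{prop:rel} and the scalar Gaussian channel give
\begin{equation}\label{HJ}
\partial_\lambda F=\mathcal H\big(\lambda,\tfrac2\rho\partial_sF\big)\ \text{ a.e.},\qquad F(0,s)=\tfrac\rho2\ln(1+s).
\end{equation}
The function $\bar F=\min_q i^{\rm RS}$ is concave and Lipschitz, and has the same value at $\lambda=0$. Where it is differentiable, its gradient is that of $i^{\rm RS}$ at a minimizer. So it also solves \eqref{HJ}.

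We conclude by a classical uniqueness argument (compare \cite[Section 3.3.3]{Evans}). Let $v=\frac2\rho\partial_s^+F$ and $\bar v=\frac2\rho\partial_s^+\bar F$. Both lie in $[0,1]$ and are non-increasing in $s$. The Lipschitz function $\Delta=|F-\bar F|$ satisfies $\partial_\lambda\Delta=b\,\partial_s\Delta$ almost everywhere, where
\[
b=\frac2\rho\int_0^1\partial_v\mathcal H\big(\lambda,tv+(1-t)\bar v\big)\,dt\in[0,p/\rho]
\]
is non-decreasing in $s$. Put $\sigma=\sigma_0-p\lambda/\rho$. For almost every $\lambda$ with $\sigma>0$, integration by parts in $s$ gives
\[
\frac d{d\lambda}\int_0^\sigma\Delta\,ds=-\frac p\rho\,\Delta(\lambda,\sigma)+\big[b\Delta\big]_{s=0}^{s=\sigma}-\int_0^\sigma\Delta\,db\le0 .
\]
Since $\Delta(0,\cdot)=0$ and $\sigma_0$ is arbitrary, $F=\bar F$. This proves Theorem~\ref{thm:main}, given Proposition~\ref{prop:rel}.

\section{Reduction to linear and bilinear estimators: Proof of Lemma~\ref{lem:lin}}\label{sec:lin}
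The lower bounds hold because the posterior mean is optimal and rows are exchangeable. For the upper bounds, call the first $N-2K$ rows the \emph{base}, and group the next $2K$ rows into $K$ disjoint pairs $(a,b)$. In this section only, slices and faces are taken relative to the base. We treat the face first.

\subsection{Smoothing}
Put $u_{ij}=(y_i,y_j,y_{ij})$, and let $G$ be an independent standard Gaussian vector. Let $f(u_{ij}+\sqrt\delta G)$ be the posterior mean of $w_{ij}$ given this argument and the base data. Set $\bar f(u)=\E_Gf(u+\sqrt\delta G)$. By Jensen's inequality and data processing,
\begin{equation}\label{risk}
\E|w_{ij}-\bar f(u_{ij})|^2\le d\cdot\tmmse_{N-2K+2}(\lambda',s').
\end{equation}
The derivatives of $\bar f$ are rescaled Hermite coefficients of $G\mapsto f(u+\sqrt\delta G)$. Bessel's inequality gives $\delta^k|\nabla^k\bar f(u)|^2\le k!\,\E_G|f(u+\sqrt\delta G)|^2$. Since $|w_{ij}|^2=O(d)$,
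\begin{equation}\label{deriv}
|\nabla^k\bar f(u_{ij})|^2=O(d\,\delta^{-k}),\qquad k=1,2 .
\end{equation}

\subsection{Projection}
Condition on the base rows and the base data. Then $\zeta_i=(\xi_i,z_i)$, $\zeta_j=(\xi_j,z_j)$ and $z_{ij}$ are independent standard Gaussian vectors. Let $\Pi$ be the orthogonal projection in $L^2$ onto the span of the coordinates of $z_{ij}$ and of $\zeta_i\otimes\zeta_j$. By \eqref{slice}, $\Pi w_{ij}=w_{ij}$. Therefore $\Pi\bar f(u_{ij})$ also satisfies the bound \eqref{risk}. Gaussian integration by parts gives
\begin{equation}\label{proj}
\Pi\bar f(u_{ij})=\E[\partial_{z_{ij}}\bar f(u_{ij})]\,z_{ij}+\E[\partial_{\zeta_i}\partial_{\zeta_j}\bar f(u_{ij})](\zeta_i,\zeta_j),
\end{equation}
where the expectations are conditional. These coefficients depend on the unknown base rows, so \eqref{proj} is not yet an estimator.

\subsection{Estimating the projection from the data}
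For each of the $K$ pairs define
\[
T_{ab}=\nabla\bar f(u_{ab})\big[(0,0,y_{ij})\big]+\nabla^2\bar f(u_{ab})\big[(y_i,0,y_{ib}),\,(0,y_j,y_{aj})\big].
\]
Differentiate $u_{ab}$ in $\zeta_a$ along $\zeta_i$, in $\zeta_b$ along $\zeta_j$, and in both. The results are
\[
(y_i,0,\sqrt\lambda\,w_{ib}),\qquad(0,y_j,\sqrt\lambda\,w_{aj}),\qquad(0,0,\sqrt\lambda\,w_{ij}).
\]
The noises $z_{ib}$ and $z_{aj}$ are centered and independent of everything else. By the chain rule, given the base and $(\zeta_i,\zeta_j,z_{ij})$, the $T_{ab}$ are thus i.i.d.\ with mean \eqref{proj}.

To bound their variance, condition instead on the base and $(\zeta_a,\zeta_b,z_{ab})$. By \eqref{norm}, $y_{ij}$ is centered with covariance of operator norm $O(1)$. The two arguments of $\nabla^2\bar f$ are independent and centered. Their covariances have operator norm $O(\ln n)$, because $\max_\mu\xi_{a\mu}^2$ and $\max_\mu\xi_{b\mu}^2$ are $O(\ln n)$. By \eqref{deriv}, $\E|T_{ab}|^2=O(d\,\delta^{-2}\ln^2n)=o(dK)$. Hence $K^{-1}\sum_{(a,b)}T_{ab}$ satisfies \eqref{risk} up to $o(d)$.

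This estimator has the form allowed in $\mathrm{bil}_N$. Indeed $u_{ab}$ is part of $\cD_N$, while $(y_i,y_{ib})$ and $(y_j,y_{aj})$ are parts of the slices of $i$ and $j$ relative to all $N$ rows. We estimate by zero the $o(d)$ coordinates $J$ not contained in the base. The bound on $\mathrm{bil}_N$ follows.

For $\mathrm{lin}_N$, let $\bar f(y_i)$ be the smoothed posterior mean of $\xi_i$, and project onto the linear functions of $\zeta_i$. The projection is $\E[\nabla\bar f(y_i)]\,y_i$. It is the conditional mean of each term of the linear estimator $K^{-1}\sum_a\nabla\bar f(y_a)\,y_i$, and each term has second moment $O(M/\delta)=o(MK)$. This completes the proof.

\section{Overlaps between components}\label{sec:overlap}
In this section and the next two, a regular point is fixed.

\begin{lemma}[Overlaps]\label{lem:overlap}
The following three quantities are $o(1)$:
\[
\max_\nu\Big|\frac{m_1\cdot x_\nu}N-q\mathbf 1_{\nu=1}\Big|,\qquad
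\max_\nu\Big|\frac{m_1\cdot m_\nu}N-q\mathbf 1_{\nu=1}\Big|,\qquad
\max_\nu\Big|\frac{x_1\cdot x'_\nu}N-q\mathbf 1_{\nu=1}\Big| .
\]
\end{lemma}
\begin{IEEEproof}
All three are $O(1)$, so convergence in probability suffices. Fix $c\in[-1,1]$ and $\epsilon>0$. With indices taken modulo $M$, put
\[
\varphi_\mu(\hat x)=\big(2x_\mu\cdot\hat x-|\hat x|^2+c\,x_{\mu+1}\cdot\hat x\big)/N .
\]
The main step is the tail bound
\begin{equation}\label{tail}
\mathbb P\big(\varphi_1(m_1)>q+c^2/4+2\epsilon\big)=o(1/M).
\end{equation}
Suppose it fails. The event $|m_1|^2>2N$ has exponentially small probability, by Jensen's inequality. So, along a subsequence, the event $\mathcal E$ that both $|m_1|^2\le2N$ and the inequality in \eqref{tail} hold has probability at least $2\eta/M$, for some $\eta>0$. We turn this into advice that contradicts Lemma~\ref{lem:advice}.

\emph{Blowing up.} Let $\theta=n^{-1/4}$. Split the noise so that $\cD_N=\cD^++\sqrt\theta\,G$, where
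\[
\cD^+=(\sqrt\lambda S,\sqrt sX)+\sqrt{1-\theta}\,Z^+ .
\]
The vector $\omega=(X,Z^+)$ is standard Gaussian. The set $\{\omega:\mathbb P(\mathcal E|\omega)\ge\eta/M\}$ has probability at least $\eta/M$. By Gaussian concentration \cite{BLM}, with probability tending to one it contains a point $\bar\omega$ with $|\bar\omega-\omega|\le\ln n$. We may also assume $\|B_{p-1}\|\le\sqrt M\ln n$ and $\max_\mu|x_\mu|^2\le2N$.

Let $e=\bar X-X$, with columns $e_\mu$. The part of $S(X+e)-S(X)$ linear in $e$ has norm at most $\sqrt{p/M}\,\|B_{p-1}\|\,|e|$. The remainder has norm at most a constant times $M^{-1/2}n^{(p-2)/2}\sum_\mu|e_\mu|^2$. Hence $|\cD^+(\bar\omega)-\cD^+(\omega)|\le c_0\ln^2n$ for a constant $c_0$.

By Cauchy--Schwarz, a set of measure $\pi$ under $\mathcal N(\bar y,\theta\Id)$ has measure at least $\pi^2e^{-|y-\bar y|^2/\theta}$ under $\mathcal N(y,\theta\Id)$. Also, replacing $\bar X$ by $X$ changes $\varphi_1$ by $O(\ln n/\sqrt n)$ on the ball $|\hat x|^2\le2N$. Regard $m_\mu(\cdot)$ as a function of the data, and let $\mathcal E_\mu$ be the event
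\[
|m_\mu(\cD^++\sqrt\theta G)|^2\le2N,\qquad\varphi_\mu\big(m_\mu(\cD^++\sqrt\theta G)\big)>q+c^2/4+\epsilon .
\]
We have shown that $\mathbb P(\mathcal E_1|\omega)\ge e^{-\sqrt n}$ with probability tending to one. By symmetry the same holds for each $\mu$.

\emph{The advice.} Given $\omega$, draw $G_1,\dots,G_M$ independently of each other and of $G$. If $\mathbb P(\mathcal E_\mu|\omega)\ge e^{-\sqrt n}$, give $G_\mu$ the law of $G$ conditioned on $\mathcal E_\mu$. Otherwise let it be standard Gaussian. Each of these laws has relative entropy at most $\sqrt n$ with respect to the standard Gaussian. So $\cA=(\cD^+,G_1,\dots,G_M)$ satisfies
\[
I(X;\cA|\cD_N)\le I(X;\cD^+)-I(X;\cD_N)+M\sqrt n=O(\theta D)+M\sqrt n=o(D).
\]
Let $\hat x_\mu=m_\mu(\cD^++\sqrt\theta G_\mu)$, replaced by $0$ if its squared norm exceeds $2N$. Then $\E\varphi_\mu(\hat x_\mu)\ge q+c^2/4+\epsilon-o(1)$.

On the other hand, Lemma~\ref{lem:advice} lets us replace $x_\mu,x_{\mu+1}$ by $m_\mu,m_{\mu+1}$ in $M^{-1}\sum_\mu\E\varphi_\mu(\hat x_\mu)$. Maximizing over $\hat x_\mu$ then bounds this average by
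\[
\frac1N\E\Big|m_1+\frac c2m_2\Big|^2+o(1)\le q+\frac{c^2}4+o(1).
\]
Here we used $|\E\,m_1\cdot m_2|\le N/(M-1)$, which follows from exchangeability and $0\le\E|\sum_\mu m_\mu|^2\le NM$. This contradiction proves \eqref{tail}.

\emph{Conclusion.} For $c=0$, the variable $(2x_1\cdot m_1-|m_1|^2)/N$ is $O(1)$ and its mean tends to $q$. By \eqref{tail} it converges to $q$ in $L^1$. Conditioning on $\cD_N$ gives $|m_1|^2/N\to q$, and then $x_1\cdot m_1/N\to q$. Now use \eqref{tail} with $\pm c$, $c>0$, and a union bound over the columns. With probability tending to one, $\max_{\nu\ne1}|m_1\cdot x_\nu|/N\le c/4+3\epsilon/c$. This gives the first claim. The second follows by conditioning on $\cD_N$.

For the third, take as advice $X'$ together with, for each $\mu$, the index $\nu$ and the sign maximizing $\pm(x_\mu-m_\mu)\cdot x'_\nu$. It carries at most $M\ln(2M)=o(D)$ information given $\cD_N$. Lemma~\ref{lem:advice} yields $\E\max_\nu|(x_1-m_1)\cdot x'_\nu|=o(N)$. It remains to apply the first claim with $X'$ in place of $X$.
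\end{IEEEproof}

For a random $M\times M$ matrix $U$, we write $U\simeq a\Id$ if $\max_{\mu,\nu}|U_{\mu\nu}|=O(1)$ and there is a random set $\mathcal G\subset[M]$, whose complement has size $o(M)$, such that $\max_{\mu,\nu\in\mathcal G}|(U-a\Id)_{\mu\nu}|=o(1)$. Each row and column of a matrix $V$ has norm at most $\|V\|$. Therefore
\begin{equation}\label{had}
U\simeq a\Id\ \text{ and }\ \|V\|=O(1)\quad\Longrightarrow\quad\sum_{\mu,\nu}|(U-a\Id)_{\mu\nu}|\,V_{\mu\nu}^2=o(M).
\end{equation}
Let $\cK_k(X,X')=\binom Nk^{-1}B_k(X)^\T B_k(X')$. Its entries equal $(x_\mu\cdot x'_\nu/N)^k$ up to a uniform error $O(\ln^kn/n)$, due to repeated indices. By Lemma~\ref{lem:overlap} and Gaussian tail bounds, for $k\ge1$,
\begin{equation}\label{gram}
\cK_k(X,X')\simeq q^k\Id,\qquad\max_{\mu,\nu}|(\cK_k(X,X)-\Id)_{\mu\nu}|=o(1).
\end{equation}

\section{The linear estimator of a fresh row}\label{sec:row}
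Let $\Lambda=\Id+HH^\T$. The minimum in $\mathrm{lin}_N$ is attained at $L=\langle H\rangle^\T\langle\Lambda\rangle^{-1}$. We have $\|L\|\le1$, because $\langle\Lambda\rangle\succeq\Id+\langle H\rangle\langle H\rangle^\T$. Put $\hat\xi_i=Ly_i$. Given the $N$-system, that is $(X,\cD_N)$, the pairs $(\xi_i,\hat\xi_i)$ of the fresh rows are i.i.d.\ centered Gaussian, with
\[
P:=\E[\hat\xi_i\xi_i^\T|X,\cD_N]=LH,\qquad\Sigma:=\E[\hat\xi_i\hat\xi_i^\T|X,\cD_N]=L\Lambda L^\T .
\]
By \eqref{norm}, $H$, $\Lambda$, $P$ and $\Sigma$ have operator norm $O(1)$. Since $\mathrm{lin}_N\to1-q$, the Pythagorean identity and \eqref{stab} give
\begin{equation}\label{close}
\E\big|\hat\xi_i-\E[\xi_i|\cD_{N'}]\big|^2=o(M)\qquad\text{for }N<i\le N'=n+o(n).
\end{equation}

\begin{lemma}[Covariances of the estimator]\label{lem:PS}
$P\simeq q\Id$ and $\Sigma\simeq q\Id$.
\end{lemma}
\begin{IEEEproof}
Take $N'=N+K$ with $K=\lfloor\sqrt n\rfloor$. In this proof, $x_\mu$ and $m_\mu$ refer to the $N'$-system, and $m^*_\mu$ is the posterior mean in its full model (Remark~\ref{rem:full}). Sums over $i$ run over the $K$ fresh rows.

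Treat the entries with repeated indices as advice. Lemma~\ref{lem:advice} gives $\E|m_\mu^*-m_\mu|^2=o(n)$. By row exchangeability and \eqref{close}, also $K^{-1}\sum_i\E(\hat\xi_{i\mu}-m^*_{i\mu})^2=o(1)$. Let $\mathcal G$ be the set of $\mu$ for which
\[
|m_\mu^*-m_\mu|^2/n,\qquad K^{-1}\sum\nolimits_i(\hat\xi_{i\mu}-m^*_{i\mu})^2,
\]
and the first two maxima of Lemma~\ref{lem:overlap} for column $\mu$, are all at most $\epsilon_n$. If $\epsilon_n\to0$ slowly enough, the complement of $\mathcal G$ has size $o(M)$. Up to errors that vanish in probability, uniformly in $\mu,\nu\in\mathcal G$,
\[
P_{\mu\nu}\approx\frac1K\sum_i\hat\xi_{i\mu}\xi_{i\nu}\approx\frac1K\sum_im^*_{i\mu}\xi_{i\nu}\approx\frac{m^*_\mu\cdot x_\nu}{N'}\approx q\mathbf 1_{\mu=\nu}.
\]
The first step is concentration of a Gaussian sample covariance, with a union bound, since $K\gg\ln M$. The second and fourth use the definition of $\mathcal G$ and Cauchy--Schwarz. For the third, the joint law of all the $x_\mu$ and $m^*_\mu$ is invariant under a common rotation of $\R^{N'}$. Restricting them to the fresh rows is thus, in law, a projection onto an independent uniform $K$-dimensional subspace. The Johnson--Lindenstrauss lemma \cite{BLM} then applies to these $2M$ vectors. The same chain, with $\hat\xi_{i\nu}$ and $m^*_\nu$ in the second factor, treats $\Sigma$.
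\end{IEEEproof}

\begin{lemma}[Isotropy]\label{lem:iso}
For $1\le k\le p-2$,
\[
\Big|\frac1M\langle B_k\rangle\langle B_k\rangle^\T-q^k\Id\Big|^2=o(n^k).
\]
\end{lemma}
\begin{IEEEproof}
The rows of $\langle B_k\rangle$ are $a_J=\langle\xi_J\rangle$. By symmetry it suffices to show, for one set $J$, that
\begin{equation}\label{isoclaim}
|a_J|^2/M=q^k+o(1),\qquad\E\sum_{J'\ne J}(a_{J'}\cdot a_J)^2=o(M^2).
\end{equation}
Pick $i\in J$ and regard it as fresh for the system of the other $N-1$ rows. In that system, let $a^-$ be the posterior mean of $\xi_{J\setminus\{i\}}$ (the all-ones vector if $k=1$), let $B^-$ be the matrix $B_k$, and define $\hat\xi_i,P,\Sigma$ as above. Set $\tilde a=\hat\xi_i\circ a^-$.

By \eqref{gram}, $\E\,a_{J\mu}^2\to q^k$ and $\E(a^-_\mu)^2\to q^{k-1}$. By Lemma~\ref{lem:PS},
\[
\E(\xi_{J\mu}-\tilde a_\mu)^2=1-2\,\E\big[P_{\mu\mu}\,\xi_{J\setminus\{i\},\mu}\,a^-_\mu\big]+\E\big[\Sigma_{\mu\mu}(a^-_\mu)^2\big]\to1-q^k .
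\]
This is also the limiting error of the posterior mean $a_{J\mu}$. Hence $|a_J-\tilde a|^2=o(M)$.

Given the smaller system, $|\tilde a|^2/M$ is a Gaussian quadratic form with mean $q|a^-|^2/M+o(1)$ and variance $O(1/M)$. The first claim in \eqref{isoclaim} follows by induction on $k$. Next, by Jensen's inequality,
\[
\E\sum_{J'\not\ni i}(a_{J'}\cdot a_J)^2\le\E|B^-a_J|^2\le2\,\E\|B^-\|^2|a_J-\tilde a|^2+2\,\E\|\Sigma\|\,|B^-{\rm diag}(a^-)|^2 .
\]
The right side is $o(M^2)+O(n^kM)=o(M^2)$. Every $J'\ne J$ misses some $i\in J$, so the second claim follows.
\end{IEEEproof}

\section{Linking the tensor and factor MMSE: Proof of Proposition~\ref{prop:rel}}\label{sec:link}
\subsection{A criterion for the regression error}
Let $\phi=y_i\otimes y_j$, and let $r=w_{ij}-T_0\phi$ for some $\cD_N$-measurable $T_0$. Define
\[
V=\E[rr^\T|\cD_N],\qquad\Theta=\E[r\phi^\T|\cD_N].
\]
We have $\E[\phi\phi^\T|\cD_N]=\langle\Lambda\otimes\Lambda\rangle\succeq\Id$. After regression on $\phi$, the residual of $w_{ij}$ has second moment matrix $V^\perp=V-\Theta\langle\Lambda\otimes\Lambda\rangle^{-1}\Theta^\T$. The noise $z_{ij}$ is independent, so regressing further on $y_{ij}$ gives
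\[
\mathrm{bil}_N=\frac1d\,\E\,{\rm Tr}\,V^\perp(\Id+\lambda V^\perp)^{-1}.
\]
For a constant $E\ge0$, the trace norm of $V^\perp-E\,\Id$ is at most $\sqrt d\,|V-E\,\Id|+|\Theta|^2$. The map $t\mapsto t/(1+\lambda t)$ is $1$-Lipschitz on $[0,\infty)$. Hence, at any $(\lambda,s)$,
\begin{equation}\label{criterion}
\E|V-E\,\Id|^2+\E|\Theta|^2=o(d)\quad\Longrightarrow\quad\mathrm{bil}_N\to\frac E{1+\lambda E}.
\end{equation}
Since $\mathrm{bil}_N\to\tau$, it remains to verify the hypothesis with $E=1-q^p$. With $A=\langle C\rangle$, we choose
\[
r=\frac1{\sqrt M}\Big(C(\xi_i\circ\xi_j)-A(\hat\xi_i\circ\hat\xi_j)\Big).
\]

\subsection{The residual is isotropic}
The two fresh rows are independent given the $N$-system, so
\[
V=\frac1M\Big\langle CC^\T-A(P\circ P)C^\T-C(P\circ P)^\T A^\T+A(\Sigma\circ\Sigma)A^\T\Big\rangle .
\]
Let $\Omega=P\circ P-q^2\Id=(P-q\Id)\circ(P+q\Id)$. By Lemma~\ref{lem:PS} and \eqref{had}, $|\Omega|^2=o(M)$. The absolute row sums of $\Omega$ are at most $\|P\|^2+1$. The second part of \eqref{gram} therefore gives
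\[
|\Omega C^\T|^2=d\sum_{\mu,\nu,\nu'}\Omega_{\mu\nu}\Omega_{\mu\nu'}\cK_{p-2}(X,X)_{\nu\nu'}\le d\,|\Omega|^2+o(dM)=o(dM).
\]
The same holds with $\Sigma$ in place of $P$. It also holds when $C$ is built from an independent replica, and hence for $A$ in place of $C$. As $\|A\|=O(\sqrt M)$, we may replace $P\circ P$ and $\Sigma\circ\Sigma$ by $q^2\Id$:
\[
\Big|V-\frac1M\big(\langle CC^\T\rangle-q^2AA^\T\big)\Big|^2=o(d).
\]
The columns of $C$ are independent and isotropic, so
\begin{equation}\label{CC}
\E|CC^\T/M-\Id|^2=O(d^2/M)=o(d).
\end{equation}
Together with Lemma~\ref{lem:iso} for $k=p-2$, this gives $\E|V-(1-q^p)\Id|^2=o(d)$.

\subsection{The residual is uncorrelated with the bilinear features}
Let $c_\mu$, $h_\mu$ and $g_\mu$ be the columns of $C$, $H$ and $\Gamma=\Lambda L^\T$. Given the $N$-system, $\xi_{i\mu}y_i$ has mean $h_\mu$ and $\hat\xi_{i\mu}y_i$ has mean $g_\mu$. The definition of $L$ gives $\langle g_\mu\rangle=\langle h_\mu\rangle$. We have
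\begin{equation}\label{Theta}
\Theta=\frac1{\sqrt M}\sum_\mu\Theta_\mu,\qquad\Theta_\mu=\langle c_\mu\otimes h_\mu\otimes h_\mu\rangle-\langle c_\mu\rangle\otimes\langle g_\mu\otimes g_\mu\rangle .
\end{equation}

\emph{Distinct columns.} Write each bracket with its own replica. Then $\Theta_\mu\cdot\Theta_\nu$ is a signed sum of four terms $d\,\langle\cK_{\mu\nu}U_{\mu\nu}^2\rangle$. Here $\cK$ is the matrix $\cK_{p-2}$ of two distinct replicas, and $U$ is one of $H^\T H'$, $H^\T\Gamma'$, $\Gamma^\T H'$, $\Gamma^\T\Gamma'$. In each case $\|U\|=O(1)$. By \eqref{gram} and \eqref{had},
\begin{equation}\label{offdiag}
\E\sum_{\mu\ne\nu}\Theta_\mu\cdot\Theta_\nu=o(dM).
\end{equation}
This step requires $p\ge3$. For matrices, every entry of $\cK_{p-2}$ would equal one.

\emph{One column.} We show that $\E|\Theta_\mu|^2=o(d)$. Drop the index $\mu$, and put $\tilde c=c-\langle c\rangle$ and $\tilde h=h-\langle h\rangle$. Since $\langle h-g\rangle=0$,
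\[
\Theta_\mu=\langle\tilde c\otimes h\otimes h\rangle+\langle c\rangle\otimes\langle(h-g)\otimes\tilde h\rangle+\langle c\rangle\otimes\langle g\otimes(h-g)\rangle .
\]
By \eqref{gram} and column exchangeability, $c\cdot c'/d$ and $h\cdot h'$ converge to constants. Hence $\tilde c\cdot\tilde c'=o(d)$ and $\tilde h\cdot\tilde h'=o(1)$. The first term has squared norm $\langle(\tilde c\cdot\tilde c')(h\cdot h')^2\rangle=o(d)$. The second is treated in the same way, using $|\langle c\rangle|^2=O(d)$.

For the third term let $\Xi_\mu=\langle(h_\mu-g_\mu)g_\mu^\T\rangle$, which satisfies $|\Xi_\mu|=O(1)$. Define
\[
\psi_\mu=(y_i^\T\Xi_\mu y_j)\,\hat\xi_{j\mu}.
\]
Taking $\{i,j\}=\{N+1,N+2\}$, the vector $\psi$ is a function of $\cD_{N+2}$, and $\E|\psi|^2=O(M)$. Averaging over the two fresh rows, and then using \eqref{close},
\[
\sum_\mu\E|\Xi_\mu|^2=\E\big[(\xi_i-\hat\xi_i)\cdot\psi\big]=\E\big[(\E[\xi_i|\cD_{N+2}]-\hat\xi_i)\cdot\psi\big]=o(M).
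\]
So $|\Xi_\mu|=o(1)$, and $\E|\Theta_\mu|^2=o(d)$. With \eqref{Theta} and \eqref{offdiag} this gives $\E|\Theta|^2=o(d)$. Proposition~\ref{prop:rel} now follows from \eqref{criterion}.

\section{Recovery of the components: Proof of Theorem~\ref{thm:rec}}
Let $s=0$, $N=n$ and $\lambda\ne\lambda_c$. We now know that $F=\min_qi^{\rm RS}$, and the minimizer is unique by Appendix~\ref{app:potential}. That appendix also proves the last sentence of the theorem.

\subsection{Upper bound}
Fix estimators $v_\nu$. For each $\mu$, let $\nu(\mu)$ maximize $|x_\mu\cdot v_\nu|$, and let $t_\mu$ be the integer in $[-n,n]$ nearest to $x_\mu\cdot v_{\nu(\mu)}$. Take as advice the $v_\nu$ and all pairs $(\nu(\mu),t_\mu)$. It carries $O(M\ln n)=o(D)$ information given $Y$, and
\[
\E|x_\mu-t_\mu v_{\nu(\mu)}|^2\le n-\E\max_\nu(x_\mu\cdot v_\nu)^2+O(1).
\]
The envelope theorem gives $\frac2\rho\partial_s^+F(\lambda,0)=1-\tilde q$. So \eqref{advice} yields $\limsup Q_n\le\tilde q$. This bound is zero when $\lambda<\lambda_c$.

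\subsection{Lower bound}
Let $\lambda>\lambda_c$, so that $\tilde q>0$. The concave function $F(\cdot,0)$ is differentiable at $\lambda$. Lemma~\ref{lem:lin} and the one-variable form of \eqref{stab} give
\begin{equation}\label{gap}
\mathrm{bil}_n\to\frac{1-\tilde q^{\,p}}{1+\lambda(1-\tilde q^{\,p})}<\frac1{1+\lambda}.
\end{equation}
Suppose $Q_n\to0$ along a subsequence. Choosing $v_\nu=x'_\nu/|x'_\nu|$ shows that $\max_\nu|x_1\cdot x'_\nu|=o(n)$. Hence $\cK_{p-2}(X,X')\simeq0$. Apply \eqref{criterion} with $r=w_{ij}$ and $E=1$. Now $V=\langle CC^\T\rangle/M$, which is controlled by \eqref{CC}. By \eqref{had},
\[
\E|\Theta|^2=\frac dM\,\E\sum_{\mu,\nu}\cK_{p-2}(X,X')_{\mu\nu}\,(H^\T H')_{\mu\nu}^2=o(d).
\]
Thus $\mathrm{bil}_n\to1/(1+\lambda)$ along the subsequence, which contradicts \eqref{gap}. Therefore $\liminf Q_n>0$.

\appendices
\section{Operator norms: Proof of \eqref{norm}}\label{app:norm}
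The columns $b_\mu$ of $B_k$ are i.i.d., centered and isotropic in dimension $\ell=\binom Nk$, with $N\le\ell=O(M)$. By Gaussian hypercontractivity, $\E(b_\mu\cdot u)^6\le5^{3k}$ for every unit vector $u$. Also $\max_\mu|b_\mu|^2\le\max_\mu|x_\mu|^{2k}=O(M)$.

We use the following consequence of \cite[Theorem 1]{Tik}. For $M\ge2\ell$ such vectors,
\[
\Big\|\sum\nolimits_\mu b_\mu b_\mu^\T\Big\|\le c_k\big(M+\max\nolimits_\mu|b_\mu|^2\big)
\]
with probability at least $1-1/\ell$, where $c_k$ depends only on the sixth moment bound. If $M<2\ell$ we first append $O(M)$ independent columns, which can only increase the norm.

It remains to control the exceptional event. The matrix Rosenthal inequality \cite[Theorem A.1]{CGT} bounds the $L^r$ norm of $\|B_k\|^2$ by a constant times $M+\ln\ell\cdot\big\|\max_\mu|b_\mu|^2\big\|_{L^r}$, which is $O(M\ln n)$. By H\"older's inequality, an event of probability at most $1/N$ contributes $o(M)$ to every $L^r$ norm.

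\section{Minimizers of the potential}\label{app:potential}
Let $s=0$ and $\kappa=\lambda/(1+\lambda)$. Then
\[
2\big(i^{\rm RS}(q)-i^{\rm RS}(0)\big)=\ln(1-\kappa q^p)-\rho\ln\big((1-q)e^q\big).
\]
For $q\in(0,1)$ this is negative exactly when $\kappa$ exceeds the ratio in \eqref{threshold}, and positive exactly when $\kappa$ is below it. So $0$ is the unique minimizer for $\lambda<\lambda_c$, and is not a minimizer for $\lambda>\lambda_c$.

The ratio is positive, tends to infinity as $q\to0$ because $p\ge3$, and tends to $1$ as $q\to1$. Hence $0<\kappa_c\le1$. Moreover $\kappa_c<1$ if and only if $((1-q)e^q)^\rho>1-q^p$ for some $q$. If $\rho<1$, this holds near $q=1$. If $\rho\ge1$ it never holds, since $e^q<1+q+q^2$ on $(0,1]$ gives
\[
\big((1-q)e^q\big)^\rho\le(1-q)e^q<1-q^3\le1-q^p .
\]

Finally, the stationary points in $(0,1)$ solve \eqref{fp}, that is
\[
\rho\lambda q^p-p\lambda q^{p-1}+p\lambda q^{p-2}-\rho(1+\lambda)=0 .
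\]
By Descartes' rule this polynomial has at most three positive roots. It equals $-\rho$ at $q=1$, so one root exceeds $1$. The potential is increasing near $0$ and near $1$. For $\lambda>\lambda_c$ it therefore has exactly two stationary points in $(0,1)$: a local maximum, followed by the unique global minimum.

\end{document}
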